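\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm,bottom=2.5cm,top=2.5cm]{geometry}
\newcommand\R{{\mathbb R}}\newcommand\Z{{\mathbb Z}}
\newcommand\eps{\varepsilon}\newcommand\jx{\langle x\rangle}
\newcommand\cF{{\mathcal F}}\newcommand\cK{{\mathcal K}}\newcommand\cN{{\mathcal N}}
\newcommand\bu{{\mathbf u}}\newcommand\fk{{\mathfrak k}}
\newtheorem{thm}{Theorem}\newtheorem{lemma}{Lemma}\newtheorem{prop}{Proposition}
\newtheorem{rmq}{Remark}[section]

\begin{document}

\title[Nonlinear waves inside the Friedlander domain]{Global existence without the null condition for nonlinear waves inside the Friedlander domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that inside the three dimensional Friedlander domain, every Dirichlet wave equation whose nonlinearity $F(\partial u,\partial^2u)$ vanishes to second order has global smooth solutions for small, compactly supported data, and that these solutions scatter. No null condition or other structure is assumed. The solutions decay no faster than $1/t$, the rate of the flat half-space, where such equations can blow up. The difference comes from the phase shift at caustics, which puts the gallery modes out of resonance.
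\end{abstract}
\maketitle

\section{Introduction and main results}

We study small solutions, on a three dimensional domain $\Omega$, of
\begin{equation}\label{NLW}
\left\{\begin{array}{l}(\partial_t^2-\Delta)u=F(\partial u,\partial^2u)\quad\text{in }\Omega,\\ u|_{t=0}=u_0,\quad \partial_tu|_{t=0}=u_1,\\ u|_{\partial\Omega}=0,\end{array}\right.
\end{equation}
where $\partial$ is the space-time gradient and $F$ vanishes to second order at the origin.

If $\Omega=\R^3$, linear waves decay like $1/t$. This just fails to be integrable, and the outcome depends on the quadratic part of $F$. John \cite{John} proved that arbitrarily small data blow up for $F=(\partial_tu)^2$, and in the quasilinear case small solutions typically form shocks \cite{Al,Ch2}. Global existence holds under the null condition of Christodoulou and Klainerman \cite{Ch,Kl}, and for some equations with a weaker structure \cite{Li}. The results outside obstacles \cite{KSS,MS} and on $\R^2\times\mathbb T$ \cite{HTY} also use a null structure. Quadratic equations without it have been solved in geometries that make the decay integrable, such as waveguides with at least three infinite directions \cite{MSS} and hyperbolic space \cite{DW}.

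Inside a strictly convex domain, rays reflect arbitrarily many times and form a caustic between consecutive reflections. The standard model is the Friedlander domain \cite{Fr},
\[
\Omega=\{(x,y):x>0,\ y\in\R^2\},\qquad \Delta_F=\partial_x^2+(1+x)\Delta_y,\qquad \Box_F=\partial_t^2-\Delta_F .
\]
Ivanovici, Lebeau and Planchon \cite{Annals} showed that the caustics cost a power $1/4$ in the dispersive estimate for short times; see \cite{ILLP} for general strictly convex domains. Ivanovici \cite{Iv} extended the estimate to all times, with the rate $t^{-3/4}$ in dimension three. She also observed that a single gallery mode disperses like a Klein-Gordon wave in the tangential variables, which here means like $1/t$. These results suggest that a convex boundary can only make \eqref{NLW} harder.

In the present work we show that for small data the opposite is true: in the Friedlander domain, no condition on $F$ is needed. Write $\jx=1+x$ and
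\[
X_0=\partial_t,\qquad X_j=\jx^{1/2}\partial_{y_j}\ \ (j=1,2),\qquad X_3=\partial_x,\qquad \bu=(X_au,X_aX_bu)_{0\le a,b\le3}.
\]
We allow any right hand side $F=\cF(x,\bu)$, where $\cF$ is smooth and real and
\begin{equation}\label{hyp}
\cF(x,0)=0,\qquad\partial_\zeta\cF(x,0)=0,\qquad |(\jx\partial_x)^j\partial_\zeta^\alpha\cF(x,\zeta)|\le C_{j,\alpha}\quad\text{for }|\zeta|\le1 .
\end{equation}
This includes every smooth $F(\partial u,\partial^2u)$ vanishing to second order.

\begin{thm}\label{main}
Let $\cF$ satisfy \eqref{hyp}, and let $r_0,\nu>0$. There exist $N$ and $\eps_0,\delta,C>0$ with the following property. Let $u_0,u_1\in C^\infty(\overline\Omega)$ be real, supported in $x+|y|\le r_0$, and compatible with the boundary condition to all orders (for instance $u_0,u_1\in C_0^\infty(\Omega)$). If
\[
\eps:=\|u_0\|_{H^{N+2}}+\|u_1\|_{H^{N+1}}\le\eps_0,
\]
then \eqref{NLW}, with $\Delta=\Delta_F$ and $F=\cF(x,\bu)$, has a unique small smooth solution on $[0,\infty)\times\overline\Omega$. For $t,T\ge1$,
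\begin{equation}\label{decay}
\int_T^{2T}\|Xu(s)\|_{L^\infty}ds\le C\eps,\qquad |Xu(t,x,y)|\le C\eps\begin{cases}t^{-1}&\text{if }|y|\ge t^\nu,\\ t^{-1+\nu}&\text{if }|y|\le t^\nu,\end{cases}
\end{equation}
and there is a finite energy Dirichlet solution of $\Box_Fu_+=0$ such that
\begin{equation}\label{scat}
\|X(u-u_+)(t)\|_{L^2}\le C\eps^2t^{-\delta}.
\end{equation}
If $(u_0,u_1)\neq0$, then $\liminf_{t\to\infty}t\|Xu(t)\|_{L^\infty}>0$.
\end{thm}

By dilation, the theorem holds for $\partial_x^2+(1+cx)\Delta_y$ with any $c>0$. It fails for $c=0$ (Remark \ref{flat}). Its last statement shows that the reason is not an integrable decay.

The reason is the following. The $k$-th gallery mode has dispersion relation
\[
\tau^2=|\theta|^2+\kappa_k^{2/3}|\theta|^{4/3},\qquad\kappa_k=\omega_k^{3/2},
\]
where $-\omega_k$ is the $k$-th zero of the Airy function. This relation is homogeneous in $(\tau,\theta,\kappa_k)$, just as the Klein-Gordon relation is homogeneous in $(\tau,\theta)$ and the mass. Hence two modes that travel together can resonate with a third one only if $\kappa_n=|\kappa_k\pm\kappa_l|$. But $\kappa_k$ is close to $\frac{3\pi}2(k-\frac14)$, so this never happens. The shift by $\frac14$ is the Maslov correction. Geometrically, a wave changes sign after two reflections and two caustics, and its square does not, so the quadratic steepening averages out.

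Mass resonances are familiar for finite Klein-Gordon systems \cite{DFX}. Our treatment of the interactions follows the normal forms of Shatah \cite{Sh} and the space-time resonance method of Germain, Masmoudi and Shatah \cite{GMS}. Here there are infinitely many masses, no spectral gap, no Lorentz boosts, and a boundary. As a substitute for the boosts we use the second order operator
\[
K=(2t\partial_t+2x\partial_x+3y\cdot\nabla_y)\partial_t+t\Delta_y,
\]
which preserves the Dirichlet condition and satisfies $[\Box_F,K]=4\partial_t\Box_F$. Second order symmetries were used in the vector field method by Andersson and Blue \cite{AB}. To apply $K$ to a nonlinear term, we factor it through vector fields and control these by an estimate in the spirit of Klainerman and Sideris \cite{KS}. The decay is then obtained from the gallery mode expansion, as in \cite{Annals,Iv}. We do not treat nonlinearities depending on $u$ itself, the Klein-Gordon equation, or other convex domains.

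We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if also $B\lesssim A$. The norm of $L^p(\Omega,dx\,dy)$ is $\|\cdot\|_p$, and $\|\cdot\|=\|\cdot\|_2$. We set $R=y_1\partial_{y_2}-y_2\partial_{y_1}$, $X'=(X_1,X_2,X_3)$ and $V=(X_0,\dots,X_3,R)$. The collection of all products of at most $j$ of these fields applied to $w$ is $V^{\le j}w$. Finally, $\chi\in C_0^\infty((-2,2))$ is even, valued in $[0,1]$, and equal to $1$ on $[-1,1]$.

\section{The half-wave propagator: spectral analysis and a commuting operator}

\subsection{Spectral analysis}
Let $\Lambda=\sqrt{-\Delta_F}$ with the Dirichlet condition, so that $\|\Lambda g\|=\|X'g\|$. After a Fourier transform in $y$, it becomes an operator $\Lambda(\theta)$ on $L^2(\R_+)$. Its orthonormal eigenbasis and its eigenvalues are (see \cite[Section 2]{Iv})
\[
e_k(x,\theta)=c_k|\theta|^{1/3}Ai(|\theta|^{2/3}x-\omega_k),\qquad\Lambda_k(\theta)=(|\theta|^2+\omega_k|\theta|^{4/3})^{1/2},
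\]
where $\omega_1>2$, $\omega_k\sim k^{2/3}$ and $c_k\sim\omega_k^{-1/4}$. We expand
\[
g(x,y)=\sum_{k\ge1}\int e^{iy\cdot\theta}e_k(x,\theta)g_k(\theta)\,d\theta ,
\]
and functions of $\theta$ and $\Lambda$ act as multipliers on the $g_k$. Let $\rho=|\theta|$ and $q=\theta/\Lambda$. Then $|q|<1$, $\nabla_y=i\Lambda q$, $\Lambda\ge\max(\rho,\rho^{2/3})$, and
\begin{equation}\label{disprel}
\begin{gathered}
3\rho\partial_\rho\Lambda_k=(2+|q|^2)\Lambda_k,\qquad3\rho\partial_\rho q=(1-|q|^2)q,\\
9\rho^2\partial_\rho^2\Lambda_k=-(2-|q|^2)(1-|q|^2)\Lambda_k,\qquad1-|q|^2\ge(1+\rho^{2/3})^{-1}.
\end{gathered}
\end{equation}

\begin{lemma}\label{gap}
For all $k,l,n$ and all signs, $|\kappa_k\pm\kappa_l\pm\kappa_n|\ge1/2$. Moreover $|\kappa_k-\kappa_l|\ge1$ if $k\ne l$.
\end{lemma}
\begin{proof}
As a function of $s=\frac23z^{3/2}$, $w=z^{1/4}Ai(-z)$ solves $w''+(1+\frac5{36s^2})w=0$, and $(w,w')$ is asymptotic to a multiple of $(\sin(s+\frac\pi4),\cos(s+\frac\pi4))$. Its Pr\"ufer angle thus satisfies $\vartheta'=1+\frac5{36s^2}\sin^2\vartheta$ and $\vartheta-s\to\frac\pi4$. Hence $0\le s+\frac\pi4-\vartheta\le\frac5{36s}$. At the zeros $s=\frac23\kappa_k$, the angle takes distinct values in $\pi\Z$. Since $\omega_k>2$, we get $\frac23\kappa_k\in\pi\Z-\frac\pi4+[0,0.08]$, with distinct integers for distinct $k$. This gives the second claim. It also puts $\frac23(\kappa_k\pm\kappa_l\pm\kappa_n)$ within $0.24$ of an odd multiple of $\pi/4$, which gives the first.
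\end{proof}

\begin{lemma}\label{weights}
For integers $i,j\ge0$ we have $\|\jx^{j/2}|\theta|^j\partial_x^ig\|\lesssim\|\Lambda^{i+j}g\|$. If $g$ is localized in $\Lambda\lesssim\lambda$ and $|\theta|\lesssim\mu$, then $\|g\|_\infty\lesssim\mu\lambda^{1/2}\|g\|$.
\end{lemma}
\begin{proof}
With $z=|\theta|^{2/3}x$ and $\mathcal A=-\partial_z^2+z\ge2$, the first bound reduces to $\|z^{j/2}\partial_z^ig\|\lesssim\|\mathcal A^{(i+j)/2}g\|$. For $i\le1$, this follows by induction from
\[
\int z^s(|g'|^2+z|g|^2)=\operatorname{Re}\int z^s\bar g\,\mathcal Ag+\frac{s(s-1)}2\int z^{s-2}|g|^2,\qquad s=0,1,\dots
\]
For $i\ge2$, use $g''=zg-\mathcal Ag$. The second bound follows from Bernstein's inequality in $y$ and $\sup_x\|g\|_{L^2_y}^2\le2\|g\|\|\partial_xg\|$.
\end{proof}

We say that $g$ has angular frequency $n$ if $Rg=ing$. For such $g$, integration in the angle of $\theta$ produces the Bessel function $J_n(|y|\rho)$. Hankel's integrals \cite[\S6.12]{Wa} give, uniformly in $n$,
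\begin{equation}\label{bessel}
J_n(z)=z^{-1/2}\sum_\pm e^{\pm iz}b_{n,\pm}(z),\qquad|(z\partial_z)^jb_{n,\pm}|\le C_j\quad\text{for }z\ge1+n^2 .
\end{equation}

\subsection{The operator $K$ and the associated vector fields}
Let $D=2x\partial_x+3y\cdot\nabla_y$, so that $K=(2t\partial_t+D)\partial_t+t\Delta_y$. From $[\Box_F,2t\partial_t+D]=4\Box_F-2\Delta_y$ we get
\begin{equation}\label{commute}
\Box_FK=(K+4\partial_t)\Box_F .
\end{equation}
The commutator $[D,X_a]$ is a bounded multiple of $X_a$, and $[K,X_a]$ is a bounded combination of the $X_bX_c$. Since $(2x\partial_x-3\rho\partial_\rho)e_k=-e_k$, we have
\begin{equation}\label{calK}
(Dg)_k=-(3\rho\partial_\rho+7)g_k,\qquad\cK:=e^{it\Lambda}De^{-it\Lambda}=D+it\Lambda(2+|q|^2).
\end{equation}

We now factor $K$. Let $v=y/t$. Fix a smooth radial function $a_0(v)$ that equals $\frac12(3-\sqrt{9-8|v|^{-2}})$ for $|v|\ge0.96$, and set
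\begin{gather*}
a=\chi(4x/t)a_0(v),\qquad p=-av,\qquad p_0=-a_0v,\\
\varpi=1-\tfrac12a(3-a)|v|^2,\qquad\varpi_0=1-\tfrac12a_0(3-a_0)|v|^2 .
\end{gather*}
Then $\varpi_0=0$ for $|v|\ge0.96$, and $p_0$ is a symbol of order $-1$ in $v$. Define
\[
\Gamma_0=2t\partial_t+D+tp\cdot\nabla_y,\qquad\Gamma_j=t\chi(4x/t)\varpi_0\,\partial_{y_j}\ \ (j=1,2),\qquad\Gamma_3=x\,p\cdot\nabla_y .
\]
These fields are tangent to the boundary. In $x\le t$, each $[X_a,\Gamma_b]$ is a combination of the $X_c$ whose coefficients are bounded together with their first $X$-derivatives.

Let $v^\perp=(-v_2,v_1)$. The identity $v\,(y\cdot\nabla_y)=t|v|^2\nabla_y-v^\perp R$ gives
\begin{equation}\label{Y}
t\nabla_y=p\,(t\partial_t+x\partial_x)+Y,\qquad Y=-\tfrac12p\,\Gamma_0+t\varpi\nabla_y+\tfrac12a(3-a)v^\perp R .
\end{equation}
The function $\varpi-\chi(4x/t)\varpi_0$ is bounded and vanishes for $x\le t/4$. Therefore
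\begin{equation}\label{factor}
K=\Gamma_0\partial_t+\Gamma_3\partial_x+Y\cdot\nabla_y,\qquad|Yw|\lesssim\jx^{1/2}(|\Gamma w|+|Vw|).
\end{equation}
The next estimate goes in the opposite direction. It is essential that there is no loss in its first term.

\begin{prop}\label{KSprop}
Let $w$ be real, smooth, compactly supported in space and zero on the boundary, and let $U=(\partial_t+i\Lambda)w$. For $t\ge2$,
\[
\|\Gamma Xw\|\lesssim\|\cK U\|+t\|\Box_Fw\|+(\log t)\|V^{\le1}Xw\| .
\]
\end{prop}
\begin{proof}
Fix $t$ and let $\phi=(i\Lambda)^{-1}U$. In this proof $\partial_t=X_0$ stands for $i\Lambda$, applied before any other operator. Then $\Gamma Xw=\operatorname{Re}\Gamma X\phi+O(t|\Box_Fw|)$. Put
\[
\cN_0=\|U\|+\|\Lambda U\|+\|RU\|,\qquad\cN=\cN_0+\|\cK U\| .
\]
It suffices to prove $\|\Gamma X\phi\|\lesssim\|\cK U\|+\cN_0\log t$. By density we may assume that $U$ has finitely many modes, with coefficients in $C_0^\infty(\R^2\setminus0)$.

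\emph{Step 1: three relations.} Fix one field $X$. For a multiplier $c(q)$ let
\[
A[c]=Xc(q)U,\qquad B[c]=X\partial_x(i\Lambda)^{-1}c(q)U .
\]
If $c$ also depends on $(x,y)$, we define $A[c](x,y)$ and $B[c](x,y)$ by freezing $(x,y)$ in $c$. Suppose first that $c=c(q)$ and $|c|+|q||\nabla c|\le1$. By Lemma \ref{weights},
\begin{equation}\label{R0}
\|A[c]\|+\|\jx A[|q|^2c]\|+\|\jx B[|q|^2c]\|\lesssim\cN_0 .
\end{equation}
Let $\fk=2+3v\cdot q+|q|^2$, so that $\cK=2x\partial_x+t\,\fk\,i\Lambda$ with $v$ on the left. By \eqref{disprel} and \eqref{calK}, the operators $[\cK,c(q)]$, $[R,c(q)]$ and $\Lambda^j[\cK,\Lambda^{-j}]$ are bounded. Hence, by Lemma \ref{weights}, the functions
\[
X\cK(i\Lambda)^{-1}cU,\qquad X\partial_x\cK(i\Lambda)^{-2}cU,\qquad RX(i\Lambda)^{-1}cU
\]
are $O(\cN)$ in $L^2$. Expand them, using $\partial_x^2=\Delta_F-\jx\Delta_y$ in the second one. The terms in which a derivative falls on $x$ or $y$ are $O(\cN_0)$, again by Lemma \ref{weights}. We obtain, in $L^2$,
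\begin{align}
tA[\fk c]+2xB[c]&=O(\cN),\label{R1}\\
tB[\fk c]+2xA[(1-\jx|q|^2)c]&=O(\cN),\label{R2}\\
tA[(v\wedge q)c]&=O(\cN).\label{R3}
\end{align}
For dyadic $h\le1$, let $S_h$ be the class of functions $c(x,y,q)$, measurable in $(x,y)$, that are supported in $h/2\le|q|\le\min(2h,1.01)$ and satisfy $|\partial_q^\alpha c|\lesssim h^{-|\alpha|}$. Expanding in Fourier series in $q/h$ shows that \eqref{R0}--\eqref{R3} hold for $c\in S_h$ too.

\emph{Step 2: reduction.} Let $\sigma_0=|q|^2-p_0\cdot q$ and $\sigma_j=\varpi_0q_j$, and abbreviate $\chi=\chi(4x/t)$. By \eqref{R1} with $c=1$,
\begin{gather*}
\Gamma_0X\phi=-t\chi A[\sigma_0]-t(1-\chi)A[|q|^2]+O(\cN),\\
\Gamma_jX\phi=t\chi A[\sigma_j],\qquad\Gamma_3X\phi=x\chi A[|q|^2]-x\chi A[\sigma_0].
\end{gather*}
The terms with $A[|q|^2]$ are controlled by \eqref{R0}. Let $\psi_h\in S_h$ form a partition of unity on $0<|q|\le1$, and let $\sigma$ be one of $\sigma_0,\sigma_1,\sigma_2$. Then $\sigma\psi_h\in hS_h$, so by \eqref{R0} the scales $h\le1/t$ contribute $O(\cN_0)$ in total. It remains to show that
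\begin{equation}\label{goal}
\|tA[\sigma\psi_h]\|_{L^2(x\le t/2)}\lesssim h\cN+\cN_0 .
\end{equation}

\emph{Step 3: division.} We split according to the size of $v$. Where $|v|h\le1/20$, we have $1.7\le\fk\lesssim1$ on the support of $\psi_h$. For $x\le t/2$ the determinant
\[
d=\fk^2-4x^2t^{-2}(1-\jx|q|^2)
\]
is then at least $1+4x^2t^{-2}\jx|q|^2$, so $\sigma\psi_h/d\in hS_h$. Add \eqref{R1} with $c=\fk\sigma\psi_h/d$ to \eqref{R2} with $c=-2x\sigma\psi_h/(td)$. The $B$ terms cancel, and we get $tA[\sigma\psi_h]=O(h\cN)$.

Where $|v|h>1/20$, we claim that $\sigma\psi_h=c_1\fk+c_2\,v\wedge q$ with $c_1,c_2\in h^2S_h$. If $|v|\le0.96$, then $h\sim1$ and $\fk\ge0.1$ for $|q|\le1.01$, so we simply divide by $\fk$. If $|v|>0.96$, only $\sigma_0$ is nonzero. With $q_r=v\cdot q/|v|$ and $q_\perp=v\wedge q/|v|$,
\[
\fk=(q_r+a_0|v|)(q_r+(3-a_0)|v|)+q_\perp^2,\qquad\sigma_0=q_r(q_r+a_0|v|)+q_\perp^2 .
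\]
Hence $\sigma_0=c\fk+(1-c)q_\perp^2$, where $c=q_r/(q_r+(3-a_0)|v|)$. The denominator is $\sim|v|$, because $(3-a_0)|v|\ge\frac32|v|\ge1.44$. Since $|v|^{-1}\lesssim h$, the claim follows. Now \eqref{R1}, \eqref{R3} and \eqref{R0} give
\[
tA[\sigma\psi_h]=-2xB[c_1]+O(h^2\cN)=O(\cN_0+h^2\cN).
\]
This proves \eqref{goal}.
\end{proof}

\section{Energy estimates in large time}

We choose, in this order, $\beta$ small, $\delta=\beta/10$, $\gamma\ll\delta$, $N\gg\gamma^{-2}$, $t_0\ge r_0+2$ large, $C_0$ large and $\eps_0$ small. We put $\eps_1=C_0\eps$, and we may assume $\eps_1^2\le\eps$. Implicit constants never depend on $C_0$ or $\eps$. In the exponents $C\beta$ and $C\gamma$, the constant $C$ is absolute.

Translate time so that the data are given at $t=t_0$. We use the classical local theory for fully nonlinear Dirichlet problems \cite{ST}, together with finite speed of propagation. There is a unique small smooth solution on $[t_0,t_0+1]$, with $\|V^{\le N}Xu\|\lesssim\eps$. It extends as long as $\bu$ stays small and a Sobolev norm of fixed order stays bounded. At each time it has compact support, contained in $x<t$.

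Set $P=\partial_t-i\Lambda$ and
\[
F=\cF(x,\bu),\qquad U=(\partial_t+i\Lambda)u,\qquad f=e^{-it\Lambda}U,\qquad|u|_p=\|V^{\le3}Xu\|_{L^p(x\le t)} .
\]
Then $PU=F$ and $\partial_tf=e^{-it\Lambda}F$. We assume that on some interval $[t_0,T_*]$,
\begin{gather}
\int_T^{2T}|u|_\infty\,dt\le\eps_1,\qquad t^{1/2}|u|_4+t^{9/10}|u|_\infty\le\eps_1,\label{B1}\\
\|f(t')-f(t)\|\le\eps t^{-\delta}\qquad(t\le t'\le2t).\label{B2}
\end{gather}
From now on all time intervals are intersected with $[t_0,T_*]$. By \eqref{B1},
\begin{equation}\label{Fsmall}
\|V^{\le2}F\|\lesssim\eps_1^2t^{-1},\qquad\|V^{\le2}F\|_\infty\lesssim\eps_1^2t^{-9/5}.
\end{equation}

We need three standard tools. First, let $\mathcal L=\Box_F-\partial_\zeta\cF(x,\bu)\cdot(X_a,X_aX_b)$ be the linearized operator. If $w$ vanishes on the boundary, multiplying $\mathcal Lw$ by $\partial_tw$ gives a norm $E(w)\sim\|Xw\|$ with
\begin{equation}\label{energy}
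\Big|\frac d{dt}E(w)\Big|\lesssim|u|_\infty E(w)+\|\mathcal Lw\| .
\end{equation}
Second, for such $w$,
\begin{equation}\label{elliptic}
\|X'^{\le j+1}X'w\|\lesssim\|X'^{\le j}\Delta_Fw\|+\|X'w\| .
\end{equation}
This follows from the local elliptic estimates and Poincar\'e's inequality on unit balls, after rescaling $y$ by $\jx^{1/2}$. Third, if $I$ is a time interval of length one, then on $I\times\Omega$
\begin{equation}\label{GN}
\|V^{\le j}w\|_{L^{rn/j}}\lesssim\|w\|_{L^\infty}^{1-j/n}\|V^{\le n}w\|_{L^r}^{j/n},\qquad r\in\{2,\infty\},\quad0\le j\le n .
\end{equation}
Indeed, let $M_j$ be the left hand side. The one dimensional Gagliardo-Nirenberg inequality on the integral curves of each field, followed by H\"older's inequality, gives $M_j^2\lesssim M_{j-1}M_{j+1}$. The same holds at fixed time for the fields $X'$.

\begin{prop}\label{high}
We have $\|V^{\le N-1}Xu\|\lesssim\eps t^{\gamma/4}$. For $j\le\sqrt N$,
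\begin{equation}\label{Fhigh}
\|V^{\le j}F\|\lesssim\eps t^{-3/4},\qquad\|V^{\le j}F\|_\infty\lesssim\eps t^{-3/2}.
\end{equation}
\end{prop}
\begin{proof}
Let $Z$ range over the products of at most $N$ factors $\partial_t,R$. They commute with $\Box_F$ and preserve the boundary condition. Let $e(t)=\sum_ZE(Zu)$ and $I=[t-1,t]$, and set
\[
m_I=\|V^{\le2}Xu\|_{L^\infty(I\times\Omega)}\lesssim\int_I|u|_\infty\,ds,\qquad\mathcal E_I=\|V^{\le N}Xu\|_{L^2(I\times\Omega)} .
\]
The chain rule and \eqref{GN} give
\[
\|V^{\le N-1}F\|_{L^2(I\times\Omega)}+\|\mathcal LZu\|_{L^2(I\times\Omega)}\lesssim m_I\mathcal E_I .
\]
For the second term, the top order part of $ZF$ is absorbed by $\mathcal L$, up to commutators that are $O(|\bu||V^{\le N}Xu|)$. The rest consists of products of at least two derivatives of $V^{\le2}Xu$, of total order at most $N-2$.

Apply \eqref{elliptic} to $\Delta_FZu=\partial_t^2Zu-ZF$ and induct on the number of space derivatives. This gives $\mathcal E_I\lesssim\sup_Ie+m_I\mathcal E_I$, hence $\mathcal E_I\lesssim\sup_Ie$. Then \eqref{energy} gives $\sup_Ie\le(1+Cm_I)e(t-1)$. By \eqref{B1}, the sum of $m_I$ over consecutive intervals up to time $t$ is $O(\eps_1\log t)$. So $\mathcal E_I\lesssim\eps t^{O(\eps_1)}$, and the first claim follows by Sobolev embedding in time.

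By \eqref{B1}, Sobolev embedding and \eqref{GN} with $r=\infty$, we get $\|V^{\le j+1}Xu\|_\infty\lesssim\eps_1t^{-4/5}$ for $j\le\sqrt N$. This implies \eqref{Fhigh}.
\end{proof}

\begin{prop}\label{weighted}
Let $W=\cK U+2tF-q\cdot(tpF)$. Then
\[
\|Df\|=\|\cK U\|\lesssim\eps t^\gamma,\qquad\|W(T)\|+\int_T^{2T}\|PW\|\,dt\lesssim\eps T^\gamma .
\]
\end{prop}
\begin{proof}
Let $z=Ku$, which vanishes on the boundary, and let $\mathcal Y=\|W\|+E(z)$. Then $\mathcal Y(t_0)\lesssim\eps$. We first show that
\begin{equation}\label{source}
\|PW\|+\|\mathcal Lz\|\lesssim|u|_\infty\big(\|\Gamma\bu\|+\eps t^{\gamma/4}\big).
\end{equation}
By \eqref{factor} and the chain rule,
\[
|KF-\partial_\zeta\cF\cdot K\bu|\lesssim(|\Gamma\bu|+|V^{\le1}\bu|)\,|V^{\le1}\bu| .
\]
Also $K\bu=(X_az,X_aX_bz)+O(|V^{\le1}\bu|)$. With \eqref{commute} and Proposition \ref{high}, this bounds $\mathcal Lz$.

Next, $P$ commutes with $\cK$, so $P\cK U=DF+2it\Lambda F+q\cdot t\nabla_yF$. Insert \eqref{Y} and use the following identities, which hold up to terms that are $O(\|F\|)$ in $L^2$:
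\begin{align*}
2it\Lambda F&\equiv2t\partial_tF-P(2tF),\\
q\cdot(tp\,\partial_tF)&\equiv P\big(q\cdot(tpF)\big)+tp\cdot\nabla_yF,\\
q\cdot(xp\,\partial_xF)&\equiv(i\Lambda)^{-1}\partial_x\Gamma_3F .
\end{align*}
They give $PW\equiv\Gamma_0F+(i\Lambda)^{-1}\partial_x\Gamma_3F+q\cdot YF$. By duality the operators $\Lambda^{-1}X'$ are bounded on $L^2$. So \eqref{factor} gives $\|PW\|\lesssim\|\Gamma F\|+\|V^{\le1}F\|$, and \eqref{source} follows.

We now bound $\Gamma\bu$. By \eqref{Fsmall}, $\|\cK U\|\lesssim\mathcal Y+\eps$. For $U_1=(\partial_t+i\Lambda)\partial_tu$, the equation and \eqref{calK} give
\begin{align*}
\operatorname{Re}\cK U_1&=K\partial_tu-2t\partial_tF,\\
\operatorname{Im}\cK U_1&=\Lambda z-(2+|q|^2)\Lambda\partial_tu-t\Lambda^{-1}\Delta_yF .
\end{align*}
Hence $\|\cK U_1\|\lesssim\mathcal Y+\eps t^{\gamma/4}$. Proposition \ref{KSprop}, applied to $u$ and $\partial_tu$, yields
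\[
\|\Gamma Xu\|+\|\Gamma X\partial_tu\|\lesssim\mathcal Y+\eps t^{\gamma/2}.
\]
The function $\Gamma u$ vanishes on the boundary, and $\Delta_F\Gamma u=\Gamma\partial_t^2u-\Gamma F+O(|\bu|)$. So \eqref{elliptic} controls the remaining components of $\Gamma\bu$:
\[
\|\Gamma\bu\|\lesssim\mathcal Y+\eps t^{\gamma/2}+\|\Gamma F\|\lesssim\mathcal Y+\eps t^{\gamma/2}+\eps_1\|\Gamma\bu\| .
\]
The last term is absorbed. By \eqref{source} and \eqref{energy}, $\mathcal Y'\lesssim|u|_\infty(\mathcal Y+\eps t^{\gamma/2})$. Gronwall's inequality and \eqref{B1} give $\mathcal Y\lesssim\eps t^\gamma$, and both claims follow.
\end{proof}

\section{Dispersive estimates for the nonlinear flow}

Fix $T\ge t_0$ and let $t\in[T,2T]$. With $n_0=\lceil1/\gamma\rceil$, define
\[
\Pi=(1-e^{-T^{-2\gamma}\Lambda^2})^{n_0},\qquad M=(1-\Pi)\,\chi(T^{-2\gamma}\Lambda)\,\chi(T^{-\gamma}iR).
\]
We split $u$ into a high frequency part, a transverse part and a gallery part:
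\[
u^{h}=(1-M)u,\qquad u^{tr}=M\chi(T^\beta|\theta|)u,\qquad u^{g}=M(1-\chi(T^\beta|\theta|))u .
\]
When $|\cdot|_p$ or the notation $\bu$ is applied to one of these pieces, we replace $\partial_t^2$ by $\Delta_F$. For $u$ itself this makes an error $O(|V^{\le2}F|)$, which is harmless by \eqref{Fsmall}. With this convention, a piece obtained by a multiplier $M'$ is $\operatorname{Re}(i\Lambda)^{-1}e^{it\Lambda}M'f$, with $\partial_t$ acting as $i\Lambda$. We write $A\lessapprox B$ for $A\lesssim T^{C\gamma}B$.

\subsection{The high frequency case}
Since $F$ need not vanish on the boundary, $u$ is not in the domain of high powers of $\Lambda$. We use its regularity in time instead.

\begin{lemma}\label{hf}
We have $|u^h|_2\lesssim\eps T^{-2/3}$ and $|u^h|_\infty\lesssim\eps T^{-4/3}$.
\end{lemma}
\begin{proof}
Let $w=R^l\partial_t^iu$ with $l\le3$ and $i\le1$. Iterating $\Lambda^2w=\Box_Fw-\partial_t^2w$ gives
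\begin{equation}\label{iterate}
w=\sum_{j<n_0}(-1)^j\Lambda^{-2j-2}\partial_t^{2j}\Box_Fw+(-1)^{n_0}\Lambda^{-2n_0}\partial_t^{2n_0}w .
\end{equation}
The heat semigroup is a contraction on $L^2$ and $L^\infty$, and $\Lambda^{-2}(1-e^{-s\Lambda^2})=\int_0^se^{-s'\Lambda^2}ds'$. So for $j\le n_0$, the operator $\Pi\Lambda^{-2j}$ has norm $O(T^{-2j\gamma})$ on both spaces. Proposition \ref{high} then gives
\[
\|\Pi w\|\lesssim\eps T^{-3/4},\qquad\|\Pi w\|_\infty\lesssim\eps T^{-3/2}.
\]
Writing $\Pi w=w-(1-\Pi)w$ and using Lemma \ref{weights}, we also get $\|X'^{\le200}\Pi w\|\lessapprox\eps$. Interpolation gives the claimed bounds for $\Pi u$. The remainder $(1-\Pi-M)u$ contributes $O(\eps T^{-10})$. Indeed, $1-\Pi$ has Gaussian decay for $\Lambda\ge T^\gamma$, and $\|R^{N-1}U\|\lesssim\eps T^\gamma$.
\end{proof}

We next extract uniform bounds on the profile. For $g$ of fixed angular frequency, set
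\[
\|g\|_Z=\sup_{\mu>0}\ \mu\Big(\sum_k\sup_{|\theta|\sim\mu}|g_k(\theta)|^2\Big)^{1/2}\lesssim\|g\|^{1/2}(\|g\|+\|Dg\|)^{1/2}.
\]
The inequality is the one dimensional Sobolev inequality in $\rho$, combined with \eqref{calK}. Let $f_{\lambda,n}$ be the part of $f$ with angular frequency $n$, smoothly localized in $\Lambda\sim\lambda$.

\begin{lemma}\label{profile}
If $L=\max(1,\lambda,|n|)\lesssim T^{2\gamma}$, then $\|f_{\lambda,n}(t)\|+\|f_{\lambda,n}(t)\|_Z\lesssim\eps L^{-100}$. Moreover,
\begin{equation}\label{lowL2}
\|\chi(|\theta|/\mu)f(t)\|\lesssim\eps\mu^{9\delta/10}\qquad(\mu\le1).
\end{equation}
\end{lemma}
\begin{proof}
Choose $s_0\in[t_0,t]$ with $s_0\sim L^{1/(2\gamma)}$. Then $\|f_{\lambda,n}(s_0)\|\lesssim\eps s_0^{-3/4}$. This follows from \eqref{iterate} and \eqref{Fhigh} if $L=\lambda$, from the bound on $R^{N-1}U$ if $L=|n|$, and from the size of the data if $L=1$. Write $f_{\lambda,n}(t)-f_{\lambda,n}(s_0)$ as a sum of increments over dyadic intervals $[s,2s]$. By \eqref{B2} and Proposition \ref{weighted}, each increment has $L^2$ and $Z$ norms $O(\eps s^{-\delta/2+\gamma/2})$. The total is $O(\eps s_0^{-\delta/4})$, which is enough since $\gamma\ll\delta$.

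Bernstein's inequality in $y$ gives
\[
\|\chi(|\theta|/\mu)F(s)\|\lesssim\mu\|\bu\|_{L^\infty_xL^2_y}\|\bu\|\lesssim\eps\mu s^\gamma,\qquad\|\chi(|\theta|/\mu)f(t_0)\|\lesssim\eps\mu .
\]
Summing $\eps\min(\mu s^{1+\gamma},s^{-\delta})$ over dyadic $s$ gives \eqref{lowL2}.
\end{proof}

Together with \eqref{B2} and Lemma \ref{weights}, this shows that $|u^{tr}|_2+|u^g|_2\lesssim\eps$.

\subsection{Transverse waves}
A wave with $\Lambda\sim\lambda$ and $|\theta|\sim\mu$ rises to the height $H=\lambda^2/\mu^2$ between two reflections. For small $\mu$ it involves many modes, and their Airy factors cannot be treated as symbols. The following linear estimate handles this case.

\begin{prop}\label{tail}
Let $T^{-5/4}\lesssim\mu\lesssim T^{-\beta}$ and $\lambda\lesssim T^{2\gamma}$. Let $g$ be localized in $\Lambda\sim\lambda$ and $|\theta|\sim\mu$, with angular frequency $|n|\lesssim T^\gamma$, and assume $\|g\|+\|Dg\|\le1$. Let $\phi=e^{it\Lambda}g$. Then, for $1\le|\alpha|\le4$ and $x\le t$,
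\begin{equation}\label{tailest}
|\phi|+|X^\alpha\Lambda^{-1}\phi|\lessapprox t^{-1}\big(\mu^{2/3}+\mathbf 1_{x>t/2}\,(t\mu)^{-2/3}\big).
\end{equation}
\end{prop}
\begin{proof}
We have $\lambda\gtrsim\mu^{2/3}$, hence $\lambda t\gtrsim t^{1/6}$ and $H\gtrsim\max(\lambda^{-1},t^{2\beta/3})$. The relevant modes have $\omega:=\omega_k\sim\lambda^2\mu^{-4/3}$, and there are $O(\omega^{3/2})$ of them. Set
\[
B=\lambda t\quad\text{if }x\le t/2,\qquad B=\lambda t\min(1,t/H)\quad\text{if }t/2<x\le t .
\]
We will prove
\begin{equation}\label{tail2}
|\phi|\lessapprox\frac{\mu\lambda^{1/2}}{1+B}+\frac{\lambda\mu^{2/3}}{(B^3+x^3\mu^2B)^{1/3}} .
\end{equation}
If $B=\lambda t$, the right hand side is $O(\mu^{2/3}/t)$. Otherwise $B=t^2\mu^2/\lambda$ and $x\sim t$, and it is $O(\lambda t^{-1}B^{-1/3})$. So \eqref{tail2} gives \eqref{tailest} for $\phi$. By Lemma \ref{weights} we may assume $B\ge t^{5\gamma}$.

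Write the radial part of $g_k$ as $\psi(\rho/\mu)\int e^{is\rho/\mu}G_k(s)\,ds$, with a fixed $\psi\in C_0^\infty((0,\infty))$. By \eqref{calK},
\[
\sum_k\int(1+s^2)|G_k|^2ds\lesssim\mu^{-2}.
\]
By Lemma \ref{weights}, the part $|s|\ge Bt^{-2\gamma}$ is bounded by the first term in \eqref{tail2}. For the rest, put $r=|y|$, $\ell=\mu r$, $\xi=x\mu^{2/3}$, and use the variable $w=(\rho/\mu)^{2/3}\sim1$. By Cauchy-Schwarz in $s$ and $k$, this part is at most
\begin{equation}\label{Ik}
C\lambda\mu^{2/3}\sup_{k,\ |s|\le Bt^{-2\gamma}}|I|,\qquad I=\int e^{it\Lambda_k}Ai(\xi w-\omega)\,e^{isw^{3/2}}J_n(\ell w^{3/2})\,\tilde\psi(w)\,dw,
\end{equation}
where $\tilde\psi\in C_0^\infty((0,\infty))$ is fixed.

\emph{The case $\ell\le Bt^{-\gamma}$.} Let primes denote derivatives in $w$. By Airy's equation, $b=e^{it\Lambda_k}Ai(\xi w-\omega)$ satisfies
\[
\mathcal Qb=b''-2it\Lambda_k'b'-it\Lambda_k''b,
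\]
where
\[
\mathcal Q=t^2(\Lambda_k'^2-\mu^{4/3}\omega)+(t^2-x^2)\mu^{4/3}\omega+x^3\mu^2w,\qquad\Lambda_k'^2-\mu^{4/3}\omega=\mu^2w\,\frac{2\omega+\frac94\mu^{2/3}w}{\omega+\mu^{2/3}w}.
\]
For $x\le t$, each of the three terms of $\mathcal Q$ is nonnegative and dominates its own derivatives. Also $\mathcal Q\gtrsim\lambda tB$. Each derivative of the other factors in $I$ costs at most $Bt^{-\gamma}\le\lambda t$. So each substitution of this identity for $b$, followed by integration by parts, gains $t^{-\gamma}$. Hence $I=O(t^{-\infty})$.

\emph{The case $\ell\ge Bt^{-\gamma}$.} Now $\ell\gg1+n^2$, so \eqref{bessel} applies. Moreover
\[
t\Lambda_k=t\mu^{2/3}\omega^{1/2}w+O(t\lambda/H)
\]
in $C^\infty$, and $t\lambda/H\lesssim t^{-\gamma}\ell$. Thus $I$ is a sum of two terms
\[
\ell^{-1/2}\int e^{i\ell'G(w)+it\mu^{2/3}\omega^{1/2}w}Ai(\xi w-\omega)\,b_0(w)\,dw .
\]
Here $\ell'=\pm\ell+s$ satisfies $|\ell'|\sim\ell$, the phase is $G=w^{3/2}+O(t^{-\gamma})$ in $C^\infty$, and $b_0$ is bounded in $C_0^\infty$. We claim that
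\begin{equation}\label{Ibound}
|I|\lesssim\ell^{-1}(1+\xi^3\ell^{-2})^{-1/3}=(\ell^3+x^3\mu^2\ell)^{-1/3}.
\end{equation}
If $\xi\omega^{1/2}\le1$, the Airy factor is bounded in $C^1$ and van der Corput's lemma gives this. Otherwise insert $Ai(z)=\frac1{2\pi}\int e^{i(\sigma^3/3+\sigma z)}d\sigma$ and set $\varsigma=(\xi\sigma+t\mu^{2/3}\omega^{1/2})/\ell'$. By stationary phase,
\[
\int e^{i\ell'(G(w)+\varsigma w)}b_0\,dw=\ell^{-1/2}e^{i\ell'G^*(\varsigma)}b_1(\varsigma)+O\big((\ell(1+|\varsigma|))^{-\infty}\big),
\]
where $G^*$ is the critical value and $b_1$ is bounded in $C^1$, with bounded support. The remainder is negligible after integration in $\sigma$, since $\ell\ge t^{4\gamma}$ and $\xi\ge t^{-C}$. We have $(G^*)'''=-G'''/(G'')^3$, which is positive and of size one. So the third derivative of the remaining phase $\sigma^3/3-\omega\sigma+\ell'G^*(\varsigma)$ is
\[
2+\xi^3(\ell')^{-2}(G^*)'''\sim1+\xi^3\ell^{-2}.
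\]
Van der Corput's lemma \cite[Ch.~VIII]{St} gives \eqref{Ibound}. With \eqref{Ik}, this proves \eqref{tail2}.

\emph{Derivatives.} For $x\ge t^\gamma H$, the Airy factors make all terms $O(t^{-\infty})$. So we work on $[0,x_0]$, where $x_0=\min(t/2,t^\gamma H)$ or $x_0=\min(t,t^\gamma H)$. There $\jx^{1/2}\mu\lessapprox\lambda$. The bound just proved applies to $\Lambda^i\partial_y^\alpha\phi$, with an additional factor $\lambda^i\mu^{|\alpha|}$. Since $\partial_x^2=-\Lambda^2-\jx\Delta_y$, two normal derivatives cost $\lessapprox\lambda^2$. A single one costs $\lessapprox\lambda$, because $x_0\gtrsim\lambda^{-1}$ and so $\sup|\partial_xw|\lesssim\lambda\sup|w|+\lambda^{-1}\sup|\partial_x^2w|$ on $[0,x_0]$ for any function $w$. This proves \eqref{tailest}.
\end{proof}

Split $u^{tr}=u'+u''$, where $u''=\chi(T^{1-3\delta}|\theta|)u^{tr}$. Decompose dyadically in $\lambda,\mu$ and into angular frequencies. Proposition \ref{weighted} allows us to apply Proposition \ref{tail} to each piece with $\mu\ge T^{-5/4}$. By Lemma \ref{weights} and \eqref{lowL2}, the part with $|\theta|\lesssim\mu$ also satisfies $|\cdot|_\infty\lessapprox\eps\mu^{1+9\delta/10}$. We use this second bound for $\mu\le T^{-5/4}$ if $x\le t/2$, and for $\mu\le T^{-1+\delta/2}$ otherwise. Since $\beta=10\delta$ and $\gamma\ll\delta$, we obtain
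\begin{equation}\label{trest}
\begin{gathered}
\|V^{\le3}Xu^{tr}\|_{L^\infty(x\le t/2)}\lesssim\eps T^{-1-2\delta},\qquad|u'|_\infty\lesssim\eps T^{-1-3\delta/2},\\
|u''|_\infty\lesssim\eps T^{-1-3\delta/10},\qquad|u''|_2\lesssim\eps T^{-4\delta/5}.
\end{gathered}
\end{equation}
The last bound comes from \eqref{lowL2}.

\subsection{Gallery waves}
The part $u^g$ involves only the modes $k\le T^{C\beta}$, and it is $O(\eps T^{-\infty})$ for $x\ge T^{C\beta}$. On its frequency support, the derivatives of order $j$ of all multipliers, and of $e_k$ in any polynomially weighted norm in $x$, are $O(T^{C\beta(1+j)})$. By \eqref{disprel}, $|\det\nabla^2\Lambda_k|\ge T^{-C\beta}$. Hence, for a cut-off $\psi$ to such frequencies, stationary phase gives
\begin{equation}\label{disp2}
\|\psi(\theta)e^{is\Lambda_k}\|_{L^1(\R^2)\to L^\infty(\R^2)}\lesssim T^{C\beta}(1+|s|)^{-1}.
\end{equation}

\begin{prop}\label{gallery}
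We have $|V^{\le3}Xu^g|\lesssim\eps T^{-1}$ for $|y|\ge T^{\sqrt\beta}$, and
\[
|u^g|_\infty\lesssim\eps T^{-1+2\sqrt\beta},\qquad\int_T^{2T}|u^g|_\infty\,dt\lesssim\eps,\qquad|u^g|_4\lesssim\eps T^{-1/2}.
\]
\end{prop}
\begin{proof}
Decompose into $O(T^{C\beta})$ pieces indexed by $(\lambda,\mu,k,n)$. Each contributes
\[
\phi=\int e^{i(y\cdot\theta+t\Lambda_k)}b(x,\theta)(f_{\lambda,n})_k(\theta)\,d\theta ,
\]
where $b$ is supported in $|\theta|\sim\mu$ and is a trigonometric polynomial of degree at most $4$ in the angle. From $\sup_{z\ge0}z^s|Ai^{(j)}(z-\omega)|\lesssim\omega^{s+j/2}$ we get
\[
|b|\lesssim L^3\mu^{1/3}\omega_k^{-1/4},\qquad L=\max(1,\lambda,|n|).
\]

\emph{The region $r=|y|\ge T^{\sqrt\beta}$.} By \eqref{bessel}, $\phi$ is a finite sum of terms
\[
(\mu/r)^{1/2}\int e^{i(t\Lambda_k\pm r\rho)}G(\rho)\,d\rho ,
\]
with $\sup|G|\lesssim\sup|b\,(f_{\lambda,n})_k|$. By Proposition \ref{weighted}, $\|G\|_{H^1}\lesssim\eps T^{C\beta}$. If $r\ll t\lambda/\mu$, one integration by parts gives $O(\eps r^{-1/2}T^{C\beta-1})$. The sum of these terms is $O(\eps/T)$.

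If $r\gtrsim t\lambda/\mu$, we use that for a phase with $|\Phi''|\ge A$,
\[
\Big|\int e^{i\Phi}G\Big|\lesssim A^{-1/2}\sup|G|+A^{-3/4}\|G'\|_{L^2}.
\]
To see this, integrate by parts at distance more than $A^{-1/2}$ from the minimum of $|\Phi'|$. By \eqref{disprel} we may take $A\sim t\lambda\mu^{-2}L^{-1}$. Therefore
\[
|\phi|\lesssim t^{-1}L^4\lambda^{-1}\mu^{7/3}\omega_k^{-1/4}\sup_{|\theta|\sim\mu}|(f_{\lambda,n})_k|+\eps T^{C\beta-5/4}.
\]
The relevant modes satisfy $\sum_k\omega_k^{-1/2}\lesssim\lambda^2\mu^{-4/3}$. So the first terms add up, over $k$, to at most $Ct^{-1}L^4\mu^{2/3}\|f_{\lambda,n}\|_Z$. By Lemma \ref{profile}, the sum over $\mu\lesssim\lambda$, over $\lambda$ and over $n$ is $O(\eps/T)$.

\emph{The region $r\le T^{\sqrt\beta}$.} Integrate by parts once, using $\rho\partial_\rho e^{it\Lambda_k}=it\rho(\partial_\rho\Lambda_k)e^{it\Lambda_k}$. For a function $g$ on $\Omega$, let $[g]=\int e^{iy\cdot\theta}\psi(\theta/\mu)g_k(\theta)\,d\theta$, where $\psi$ is a suitable radial cut-off to an annulus. By \eqref{calK},
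\[
|\phi|\lesssim T^{C\beta-1}\big(T^{\sqrt\beta}\|[U]\|_{L^\infty_y}+\|[\cK U]\|_{L^\infty_y}\big).
\]
Bernstein's inequality and Proposition \ref{weighted} give $|\phi|\lesssim\eps T^{C\beta+\sqrt\beta-1}$, hence the bound on $|u^g|_\infty$. By \eqref{Fsmall},
\[
\|[\cK U-W]\|_{L^\infty_y}\lesssim T^{C\beta}t\|F\|_\infty\lesssim\eps T^{-1/2}.
\]
By the $TT^*$ argument, \eqref{disp2} gives the $L^4_{t,y}$ Strichartz estimate for $e^{it\Lambda_k}$, with constant $T^{C\beta}$. Both $PU$ and $PW$ are $O(\eps T^\gamma)$ in $L^1([T,2T];L^2)$. So Duhamel's formula and Bernstein's inequality show that $[U]$ and $[W]$ are $O(\eps T^{C\beta})$ in $L^4([T,2T];L^\infty_y)$. This region thus contributes $O(\eps T^{C\beta+\sqrt\beta-1/4})$ to $\int_T^{2T}|u^g|_\infty dt$.

Finally we bound $|u^g|_4$. In the first region, interpolate with $|u^g|_2\lesssim\eps$. In the second, $u^g$ is negligible outside a set of volume $T^{2\sqrt\beta+C\beta}$, and the pointwise bound suffices.
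\end{proof}

Combining Lemma \ref{hf}, \eqref{trest} and Proposition \ref{gallery}, we get
\begin{equation}\label{improved}
\int_T^{2T}|u|_\infty\,dt+t^{1/2}|u|_4+t^{1-2\sqrt\beta}|u|_\infty+t\|Xu\|_{L^\infty(|y|\ge t^{\sqrt\beta})}\lesssim\eps .
\end{equation}

\section{Quadratic interactions of gallery modes. Proof of Theorem \ref{main}}

It remains to improve \eqref{B2}. This is the only place where Lemma \ref{gap} is used.

\begin{prop}\label{conv}
For $T\le T'\le2T$ we have $\|f(T')-f(T)\|\lesssim\eps_1^2T^{-\delta}$.
\end{prop}
\begin{proof}
Let $Q(w,\tilde w)=\frac12\partial_\zeta^2\cF(x,0)(\mathbf w,\tilde{\mathbf w})$. By \eqref{B1}, $\|F-Q(u,u)\|\lesssim\eps_1^3T^{-19/10}$. We expand $Q(u,u)$ in $x\le t$, outside of which it vanishes, and estimate each product in $L^2$ by putting one factor in $L^\infty$.

By Lemma \ref{hf}, the terms containing $u^h$ are $O(\eps_1^2T^{-3/2})$. By \eqref{trest}, the terms containing $u'$ are $O(\eps^2T^{-1-3\delta/2})$. So is $Q(u'',u^g)$, since $u^g$ is negligible for $x\ge t/2$. Finally $Q(u'',u'')$ is $O(\eps^2T^{-1-11\delta/10})$. It therefore suffices to prove
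\begin{equation}\label{gg}
\Big\|\int_T^{T'}e^{-it\Lambda}Q(u^g,u^g)\,dt\Big\|\lesssim\eps_1^2T^{-1/200}.
\end{equation}

\emph{Step 1: smoothing.} The coefficients $g_k(t,\theta)$ of the profile of $u^g$ satisfy
\[
\|g_k\|_{H^1_\theta}\lesssim\eps T^{C\beta},\qquad\|\partial_tg_k\|_{L^2_\theta}\lesssim\eps T^{-1},
\]
by Propositions \ref{high} and \ref{weighted} and by \eqref{Fsmall}. Convolve them with a compactly supported mollifier at scale $T^{-1/100}$. Call the results $\tilde g_k$, and the corresponding wave $\tilde u$. Then
\[
\|g_k-\tilde g_k\|_{L^2}\lesssim\eps T^{C\beta-1/100},\quad|\partial_\theta^\alpha\tilde g_k|\lesssim\eps T^{C\beta+(1+|\alpha|)/100},\quad|\partial_t\tilde g_k|\lesssim\eps T^{-99/100}.
\]
By Cauchy-Schwarz, the Fourier transform of $\tilde g_k$ is $O(\eps T^{C\beta})$ in $L^1$. So \eqref{disp2} gives $|\tilde\bu|\lesssim\eps T^{C\beta-1}$. With Proposition \ref{gallery}, replacing $u^g$ by $\tilde u$ in \eqref{gg} costs $O(\eps^2T^{2\sqrt\beta+C\beta-1/100})$.

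The Fourier transform in $y$ of $Q(\tilde u,\tilde u)$ is a sum of $O(T^{C\beta})$ terms
\[
\int e^{it\tau}\,b(t,x,\theta_1,\theta_2)\,d\theta_1,\qquad\theta_2=\theta-\theta_1,\qquad\tau=\tau_1+\tau_2 ,
\]
where $\tau_1=\pm\Lambda_k(\theta_1)$ and $\tau_2=\pm\Lambda_l(\theta_2)$, with independent signs. The amplitude is supported in $T^{-\beta}\lesssim|\theta_i|\lesssim T^{2\gamma}$, and
\[
\|\partial^\alpha_{\theta_1,\theta_2}b\|_{L^2_x}+T\|\partial_tb\|_{L^2_x}\lesssim\eps^2T^{C\beta(1+|\alpha|)+(2+|\alpha|)/100}.
\]

\emph{Step 2: different velocities.} Let $q_i=\theta_i/\tau_i$. By \eqref{disprel}, $\nabla\tau_i=\frac13q_i+\frac23q_i/|q_i|^2$. Since $|q_i|<1$,
\begin{equation}\label{vel}
|\nabla_{\theta_1}\tau|=|\nabla\tau_1-\nabla\tau_2|\ge\frac{2|q_1-q_2|}{3|q_1||q_2|}-\frac{|q_1-q_2|}3\ge\frac{|q_1-q_2|}3 .
\end{equation}
Insert the cut-off $\chi(T^{1/4}|\nabla_{\theta_1}\tau|)$. On the support of its complement, each integration by parts in $\theta_1$ gains $T^{C\beta-1/2}$, so that part is negligible.

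\emph{Step 3: nearly equal velocities.} On the remaining set, $|q_1-q_2|\lesssim T^{-1/4}$ by \eqref{vel}. We integrate by parts in time, using the operator $\tau-\Lambda(\theta)$ on $L^2_x$. This gives
\begin{equation}\label{nf}
\Big\|\int_T^{T'}e^{it(\tau-\Lambda(\theta))}b\,dt\Big\|_{L^2_x}\lesssim\frac{\eps^2T^{C\beta+1/50}}{d},\qquad d=\inf_n\big||\tau|-\Lambda_n(\theta)\big| .
\end{equation}
To bound $d$ from below, note that the dispersion relation can be written as
\[
(\tau_i,\theta_i)=\varkappa_i\,\Xi(q_i),\qquad\Xi(q)=\frac{|q|^2}{(1-|q|^2)^{3/2}}\,(1,q),\qquad\varkappa_1=\pm\kappa_k,\quad\varkappa_2=\pm\kappa_l .
\]
Both $|q_i|$ and $1-|q_i|$ are at least $T^{-C\beta}$. So, with $\varkappa=\varkappa_1+\varkappa_2$,
\begin{equation}\label{sum}
(\tau,\theta)=\frac{\varkappa}{\varkappa_1}(\tau_1,\theta_1)+O(T^{C\beta-1/4}).
\end{equation}

Suppose that $\varkappa\ne0$. Then $1\le|\varkappa|\le T^{C\beta}$. By \eqref{sum}, $|\theta|\ge T^{-C\beta}$, and for given $\theta$ the variable $\theta_1$ lies in a disc of radius $T^{C\beta-1/4}$. By \eqref{sum} and homogeneity,
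\[
|\tau|=\big(|\theta|^2+|\varkappa|^{2/3}|\theta|^{4/3}\big)^{1/2}+O(T^{C\beta-1/4}).
\]
Lemma \ref{gap} gives $||\varkappa|-\kappa_n|\ge1/2$ for all $n$, so $d\ge T^{-C\beta}$. Integrating \eqref{nf} in $\theta_1$ and taking the $L^2$ norm in $\theta$ gives $O(\eps^2T^{C\beta+1/50-1/2})$.

Suppose that $\varkappa=0$. Then $k=l$, the signs are opposite, and $|\theta|\lesssim T^{C\beta-1/4}$ by \eqref{sum}. Hence
\[
|\tau|=|\Lambda_k(\theta_1)-\Lambda_k(\theta_1-\theta)|\le T^{C\beta}|\theta|\ll|\theta|^{2/3}\le\Lambda_1(\theta),
\]
and $d\gtrsim|\theta|^{2/3}$. The $L^2$ norm of $|\theta|^{-2/3}$ on this disc is $O(T^{C\beta-1/12})$. This case thus contributes $O(\eps^2T^{C\beta+1/50-1/12})$, and \eqref{gg} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\beta$ so small that $2\sqrt\beta<\min(\nu,1/10)$. For $C_0$ large and then $\eps_0$ small, \eqref{B1} and \eqref{B2} hold on $[t_0,t_0+1]$. On any interval where they hold, \eqref{improved} and Proposition \ref{conv} improve them by a factor $2$. By Proposition \ref{high} and continuity, the solution is global and the estimates hold for all times. Then \eqref{improved} gives \eqref{decay}. By Proposition \ref{conv}, $f(t)=f_+ +O(\eps^2t^{-\delta})$ in $L^2$ for some $f_+$. This is \eqref{scat}, with $u_+=\operatorname{Re}(i\Lambda)^{-1}e^{it\Lambda}f_+$.

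For the last statement, write $F=\int_0^1\partial_\zeta\cF(x,s\bu)\,ds\cdot\bu$, so that $u$ solves a linear equation to which \eqref{energy} applies. For nonzero data this gives $\|Xu(t)\|\ge ct^{-O(\eps)}$ with $c>0$, which forces $f_+\ne0$. Approximate $f_+$ in $L^2$ by finitely many modes with coefficients in $C_0^\infty(\R^2\setminus0)$. By non-stationary phase, for large $t$ a fixed amount of the energy lies in a set $\{x\le C,\ |y|\le Ct\}$. This set has volume $O(t^2)$, so $\|Xu(t)\|_\infty\ge c/t$.
\end{proof}

\begin{rmq}\label{flat}
John's blow-up persists in the flat half-space, by the argument of Zhou \cite{Zh}. Suppose that $u$ is a global smooth Dirichlet solution of
\[
(\partial_t^2-\partial_x^2-\Delta_y)u=(\partial_tu)^2,\qquad u_0=0,\qquad0\le u_1\in C_0^\infty(\Omega),\quad u_1\ne0 .
\]
The functions $w_\pm=(\partial_t\pm\partial_x)\int u\,dy$ satisfy $(\partial_t\mp\partial_x)w_\pm=\int(\partial_tu)^2dy$. In particular $w_+\ge0$. Choose $x_0$ with $w_-(0,x_0)>0$. On the plane $x=t+x_0$, the support of $u(t)$ has area $O(1+t)$. By Cauchy-Schwarz, along this line
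\[
\frac{dw_-}{dt}\ge\frac{c\,(w_++w_-)^2}{1+t}\ge\frac{c\,w_-^2}{1+t}.
\]
So $w_-$ blows up in finite time, however small $u_1$ is.
\end{rmq}

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, Blowup of small data solutions for a class of quasilinear wave equations in two space dimensions, II, \emph{Acta Math.} 182 (1999), 1--23.
\bibitem{AB} L. Andersson and P. Blue, Hidden symmetries and decay for the wave equation on the Kerr spacetime, \emph{Ann. of Math.} 182 (2015), 787--853.
\bibitem{Ch} D. Christodoulou, Global solutions of nonlinear hyperbolic equations for small initial data, \emph{Comm. Pure Appl. Math.} 39 (1986), 267--282.
\bibitem{Ch2} D. Christodoulou, \emph{The formation of shocks in 3-dimensional fluids}, EMS, 2007.
\bibitem{DW} W. Dai and C. Wang, Global existence for quasilinear wave equations on hyperbolic space, arXiv:2607.16063.
\bibitem{DFX} J.-M. Delort, D. Fang and R. Xue, Global existence of small solutions for quadratic quasilinear Klein-Gordon systems in two space dimensions, \emph{J. Funct. Anal.} 211 (2004), 288--323.
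\bibitem{Fr} F. G. Friedlander, The wave front set of the solution of a simple initial-boundary value problem with glancing rays, \emph{Math. Proc. Cambridge Philos. Soc.} 79 (1976), 145--159.
\bibitem{GMS} P. Germain, N. Masmoudi and J. Shatah, Global solutions for the gravity water waves equation in dimension 3, \emph{Ann. of Math.} 175 (2012), 691--754.
\bibitem{HTY} F. Hou, F. Tao and H. Yin, Global existence and scattering of small data smooth solutions to a class of quasilinear wave systems on $\R^2\times\mathbb T$, arXiv:2405.03242.
\bibitem{Iv} O. Ivanovici, Dispersive estimates for the wave and the Klein-Gordon equations in large time inside the Friedlander domain, arXiv:2012.08354.
\bibitem{ILLP} O. Ivanovici, R. Lascar, G. Lebeau and F. Planchon, Dispersion for the wave equation inside strictly convex domains II: the general case, arXiv:1605.08800.
\bibitem{Annals} O. Ivanovici, G. Lebeau and F. Planchon, Dispersion for the wave equation inside strictly convex domains I: the Friedlander model case, \emph{Ann. of Math.} 180 (2014), 323--380.
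\bibitem{John} F. John, Blow-up for quasilinear wave equations in three space dimensions, \emph{Comm. Pure Appl. Math.} 34 (1981), 29--51.
\bibitem{KSS} M. Keel, H. Smith and C. Sogge, Global existence for a quasilinear wave equation outside of star-shaped domains, \emph{J. Funct. Anal.} 189 (2002), 155--226.
\bibitem{Kl} S. Klainerman, The null condition and global existence to nonlinear wave equations, \emph{Lectures in Appl. Math.} 23 (1986), 293--326.
\bibitem{KS} S. Klainerman and T. Sideris, On almost global existence for nonrelativistic wave equations in 3D, \emph{Comm. Pure Appl. Math.} 49 (1996), 307--321.
\bibitem{Li} H. Lindblad, Global solutions of quasilinear wave equations, \emph{Amer. J. Math.} 130 (2008), 115--157.
\bibitem{MS} J. Metcalfe and C. Sogge, Hyperbolic trapped rays and global existence of quasilinear wave equations, \emph{Invent. Math.} 159 (2005), 75--117.
\bibitem{MSS} J. Metcalfe, C. Sogge and A. Stewart, Nonlinear hyperbolic equations in infinite homogeneous waveguides, \emph{Comm. Partial Differential Equations} 30 (2005), 643--661.
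\bibitem{Sh} J. Shatah, Normal forms and quadratic nonlinear Klein-Gordon equations, \emph{Comm. Pure Appl. Math.} 38 (1985), 685--696.
\bibitem{ST} Y. Shibata and Y. Tsutsumi, Local existence of solution for the initial boundary value problem of fully nonlinear wave equation, \emph{Nonlinear Anal.} 11 (1987), 335--365.
\bibitem{St} E. M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.
\bibitem{Wa} G. N. Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed., Cambridge University Press, 1944.
\bibitem{Zh} Y. Zhou, Blow up of solutions to the Cauchy problem for nonlinear wave equations, \emph{Chinese Ann. Math. Ser. B} 22 (2001), 275--280.
\end{thebibliography}

\end{document}
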